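\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\hE}{\widehat{\mathcal E}}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\fb}{\mathfrak b}
\newcommand{\one}{\mathbf 1}
\newcommand{\tP}{\widetilde\Phi}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}

\title{Derivation of the Kirchhoff--Onsager Vortex Law from the Many-Body Schr\"odinger Equation in Two Dimensions}
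\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the motion of quantized vortices from the linear Schr\"odinger equation for $N$ bosons on a two dimensional torus. The particles interact through $e^{2sN}V(e^{sN}x)$, where $V$ is any nonnegative radial potential of compact support, hard discs included. We work in the Thomas--Fermi regime $s\to0$ and allow $s\ge N^{-\kappa}$ for every $\kappa<1/2$. Suppose the initial state has the vorticity and the energy of finitely many unit vortices. We prove that, up to the first vortex collision, the reduced density matrix converges in trace norm to the projector onto the vortex state whose centers solve the Kirchhoff--Onsager equations. The particle current obeys the corresponding law of large numbers. The proof does not compare the gas with a solution of the Gross--Pitaevskii equation.
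\end{abstract}

\noindent\textbf{MSC class:} 81V70, 35Q55, 35Q56, 76Y05\\
\textbf{Keywords:} quantized vortices, dilute Bose gas, Thomas--Fermi regime, point vortex dynamics

\tableofcontents

\section{Introduction}

Onsager \cite{Ons} and Feynman \cite{Fey} predicted that the circulation of a superfluid is quantized and is carried by vortices. In two dimensions these vortices should move like the point vortices of an ideal fluid. The aim of this paper is to obtain this law of motion from the microscopic theory.

We consider $N$ bosons on $\T=\R^2/\Z^2$. Their wave function solves $i\partial_t\Psi_t=H_N\Psi_t$ with
\begin{equation}\label{HN}
H_N=-\sum_{j=1}^N\Delta_j+\sum_{j<k}V_N(x_j-x_k),\qquad V_N(x)=e^{2sN}V(e^{sN}x).
\end{equation}
Jeblick, Leopold and Pickl \cite{JLP} studied this Hamiltonian on $\R^2$, for bounded $V$ and fixed $s>0$. They proved that a condensate persists and follows the Gross--Pitaevskii equation
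\begin{equation}\label{GP}
i\partial_t\phi=-\Delta\phi+\e^{-2}|\phi|^2\phi,\qquad \e^{-2}=4\pi/s .
\end{equation}
The healing length $\e$ is the size of a vortex core. For fixed $s$ it is comparable to the size of the system. Vortices become point particles only in the Thomas--Fermi regime $s\to0$.

For the equation \eqref{GP} the limit $\e\to0$ is understood. Colliander and Jerrard \cite{CJ} and Lin and Xin \cite{LX} proved that the vortices of well prepared solutions obey the Kirchhoff--Onsager equations; see also \cite{JSp,ZBJ}, and \cite{Ser} for many vortices. Composing this limit with that of \cite{JLP} gives little. The Gr\"onwall estimate in \cite{JLP} has a growth rate which is polynomial in quantities such as $\|\nabla\phi_t\|_\infty$, and these are at least of order $1/\e$ in the presence of a vortex. That route cannot reach couplings larger than a power of $\ln N$.

We take the two limits together, and allow
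\[
1\ll \e^{-2}\le 4\pi N^{\kappa},\qquad \kappa<\tfrac12 .
\]
In this range we prove that the gas remains completely condensed and that its vortices follow the Kirchhoff--Onsager law. The interaction energy of the vortices is of order one per particle. It has to be resolved on top of a bulk energy $1/(2\e^2)$ and a core energy of order $|\ln\e|$.

The derivation of \eqref{GP} at fixed coupling has a long history; see \cite{ESY,Pic} in three dimensions and \cite{KSS,JLP,Rei} in two. For ground states in two dimensions we refer to \cite{LSY,CCS,FGJMO}. Lieb and Seiringer \cite{LS} derived the Gross--Pitaevskii functional for rotating gases at fixed coupling, which accounts for vortices at rest. The compressible Euler equations were obtained from many-body dynamics in \cite{CSWZ,CSZ}. Those results concern smooth flows and do not resolve single vortices. To our knowledge the law of motion of individual vortices has not been derived from the $N$-body equation before, except through the iterated limit described above.

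The dependence of $V_N$ on $N$ is a choice of units. After rescaling, \eqref{HN} describes $N$ particles with the fixed interaction $V$ in a box of side $e^{sN}$. Let $\rho$ be their density and $\mathfrak a$ the scattering length of $V$. The small parameter of the two dimensional gas is $Y=1/|\ln(\rho\mathfrak a^2)|\approx1/(2sN)$. The Gross--Pitaevskii regime is $N\sim Y^{-1}$. We treat $Y^{-1}\ll N\le Y^{-2+\delta}$ for any $\delta>0$.

\section{Main result}

Let $V:\R^2\to[0,\infty]$ be measurable, radial, compactly supported and not zero almost everywhere. The operator $H_N$ is defined by its quadratic form on the symmetric functions in $H^1(\T^N)$ of finite potential energy. It acts in the closure $\mathcal H_N\subset L^2_s(\T^N)$ of this domain. Functions of $H_N$ are extended by zero on $\mathcal H_N^\perp$.

We write $x^\perp=(-x_2,x_1)$. Let $G$ be the even function on $\T$ with $\Delta G=2\pi(\delta_0-1)$ and $G(x)-\ln|x|\to0$ as $x\to0$. Fix degrees $d_1,\dots,d_n\in\{\pm1\}$ with $\sum_id_i=0$. For distinct points $z=(z_1,\dots,z_n)$ put
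\[
\psi_z=\sum_id_i\,G(\cdot-z_i),\qquad W(z)=-2\pi\sum_{i\ne k}d_id_k\,G(z_i-z_k).
\]
Choose initial positions $z(0)$ and a mean current $m\in-2\pi(\sum_id_iz_i(0))^\perp+2\pi\Z^2$. The Kirchhoff--Onsager equations are
\begin{equation}\label{KO}
\dot z_i=2m+2\sum_{k\ne i}d_k\nabla^\perp G(z_i-z_k).
\end{equation}
They conserve $W$ and $\sum_id_iz_i$. The associated current is
\[
j_t=m+\nabla^\perp\psi_{z(t)},\qquad \curl j_t=2\pi\sum_id_i\delta_{z_i(t)} .
\]
The condition on $m$ says that all circulations of $j_t$ lie in $2\pi\Z$. Hence there is a function $\varphi_t$, unique up to a constant phase, with $|\varphi_t|=1$ and $\nabla\varphi_t=ij_t\varphi_t$ away from the vortices.

For $A\subset\T$ or $A\subset\R^2$ let
\[
\mathcal G_\e(u;A)=\int_A|\nabla u|^2+\frac1{2\e^2}(1-|u|^2)^2 .
\]
The core energy $c_0$ is the limit as $\e\to0$ of $\min\mathcal G_\e(u;B_1)-2\pi\ln(1/\e)$, where the minimum is taken over $u$ with $u(x)=x_1+ix_2$ on $\partial B_1$; see \cite{BBH}. The energy per particle of the vortex configuration is
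\[
E_N=\frac1{2\e^2}+n\Big(2\pi\ln\frac1\e+c_0\Big)+W(z(0))+|m|^2 .
\]

With $p=-i\nabla$, the current tested against a smooth real vector field $X$ is the self-adjoint operator
\[
\cJ(X)=\frac1{2N}\sum_{j=1}^N\big(X(x_j)\cdot p_j+p_j\cdot X(x_j)\big).
\]
We say that self-adjoint operators $A_N$ converge to $c\in\R$ \emph{in probability} in the states $\Psi_N$ if $\|\one(|A_N-c|>\delta)\Psi_N\|\to0$ for all $\delta>0$. We write $\gamma^{(1)}_\Psi=\operatorname{Tr}_{2,\dots,N}|\Psi\rangle\langle\Psi|$ and $j(u)=\operatorname{Im}(\bar u\nabla u)$.

\begin{theorem}\label{main}
Let $s=s_N\to0$ with $s\ge N^{-\kappa}$ for some $0<\kappa<1/2$, and let $\e^2=s/(4\pi)$. Let $z(t)$, $0\le t\le T$, be a solution of \eqref{KO} without collisions.
\begin{enumerate}
\item[(a)] Let $\Psi_0\in\mathcal H_N$ be normalized, and assume that
\begin{align}
&\cJ(X)\to\int X\cdot j_0\ \text{ in probability in $\Psi_0$, for all smooth $X$ with }\dv X=0,\label{H1}\\
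&\|\one(H_N/N>E_N+\delta)\Psi_0\|\to0\ \text{ for all }\delta>0.\label{H2}
\end{align}
Then, for every $t\in[0,T]$, the solution $\Psi_t=e^{-itH_N}\Psi_0$ satisfies
\[
\lim_{N\to\infty}\gamma^{(1)}_{\Psi_t}=|\varphi_t\rangle\langle\varphi_t|\quad\text{in trace norm.}
\]
Moreover, $\cJ(X)\to\int X\cdot j_t$ in probability in $\Psi_t$ for every smooth vector field $X$.
\item[(b)] Let $\phi_N$ be smooth with $\|\phi_N\|=1$, $\|\phi_N\|_\infty\le C$ and $\|\Delta\phi_N\|\le C\e^{-2}$. Assume that $j(\phi_N)\to j_0$ in distributions and that
\[
\|\nabla\phi_N\|^2+\frac1{2\e^2}\|\phi_N\|_4^4\le E_N+o(1).
\]
Then the normalized projection of $\phi_N^{\otimes N}$ onto $\mathcal H_N$ satisfies \eqref{H1} and \eqref{H2}.
\end{enumerate}
\end{theorem}

\noindent\textbf{Remark:}
\begin{enumerate}
\item Functions $\phi_N$ as in (b) exist for every configuration. They are the usual well prepared data \cite{BBH,CJ}: multiply $\varphi_0$ near each $z_i(0)$ by the radial core profile on the scale $\e$, and normalize.
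\item Condensation is not assumed in (a). It is part of the conclusion, also at $t=0$.
\item The exponent $1/2$ has a physical meaning. The first quantum correction to the energy per particle is of order $1/(s^2N)$, up to a logarithm; compare \cite{FGJMO}. At $s\approx N^{-1/2}$ it becomes as large as $W$. Beyond that point $E_N$ would have to be modified. We do not treat that range, nor the thermodynamic limit, and we obtain no rate of convergence.
\item Lemma \ref{classical} below also applies to the solution of \eqref{GP} with the data in (b), and shows that it has the same limit $\varphi_t$ up to a phase. For these data the theorem thus extends the conclusion of \cite{JLP} to the Thomas--Fermi regime on the torus.
\end{enumerate}

\section{Organization of the proof}

The method of \cite{Pic,JLP} counts the particles outside a solution of \eqref{GP}. We instead follow a single observable $\widehat L_t$, built from the current, which measures how far the vortices are from $z(t)$. Its time derivative is given by the local conservation of momentum. As in \cite{CJ,LX}, this derivative is controlled by the energy in excess of that of the vortices.

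It is not enough to follow the expectation of $\widehat L_t$. A part of the wave function that has lost its vortices has released an energy of order $|\ln\e|$, so even a small such part would spoil the estimate. We therefore estimate the probability that $\widehat L_t$ crosses a slowly rising barrier. Only states near the barrier contribute, and their vortices are still in place.

The steps are as follows.
\begin{enumerate}
\item Section \ref{secpre} contains the notation and the facts on classical vortices that we use.
\item In Section \ref{secmic} we show that $H_N$ can be replaced, in norm, by a Hamiltonian with a weak and smooth potential of the same scattering length.
\item In Section \ref{secproof} we define $\widehat L_t$, state the two main estimates, and deduce part (a).
\item Section \ref{secest} contains the proofs of these estimates and of part (b).
\end{enumerate}
To pass from the quantum state to classical fields we use coherent states for the low momentum modes, as in \cite{LS}; see also \cite{AN,LNR}. We realize them with auxiliary oscillators, following \cite{AK}. This is where Bose symmetry enters.

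\section{Preliminaries}\label{secpre}

\begin{notation}
\begin{enumerate}
\item Constants $C$ and errors $o(1)$ may depend on $V$, $\kappa$, $T$, the trajectory and fixed auxiliary quantities. They are uniform in $t\in[0,T]$. We always take $N$ large. We write $\langle A\rangle_\Phi=\langle\Phi,A\Phi\rangle$, and $|x|$ is the distance to $0$ in $\T$.
\item A \emph{first order observable} and its symbol are
\[
\widehat A=\cJ(X)+\frac1N\sum_jq(x_j)+c,\qquad A(u)=\int\big(X\cdot j(u)+q|u|^2\big)+c,
\]
where $X$, $q$ and $c$ are real and range over bounded subsets of $C^\infty$ and $\R$. The unitary $e^{i\sigma\widehat A}$ transports each particle along $X$ for the time $\sigma/N$ and multiplies by a smooth factor. It preserves smooth functions, and
\begin{equation}\label{flow}
\|\nabla_1e^{i\sigma\widehat A}\Phi\|\le C(\|\nabla_1\Phi\|+\|\Phi\|)\qquad(|\sigma|\le2N).
\end{equation}
\item We put $\eta=N^{-(1-2\kappa)/20}$ and $K_0=\eta^{-2}/\e$. For $K\in[K_0,2K_0]$ we have
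\begin{equation}\label{par}
K^{-1}\le\eta^2,\qquad \e^{-2}K^{-2}\le\eta^4,\qquad K^4\le CN\eta^{12},\qquad \e^{-4}\le CN\eta^{20}.
\end{equation}
We write $P=\one(|p|\le K)$, $Q=1-P$ and $D=\operatorname{rank}P\le CK^2$.
\end{enumerate}
\end{notation}

We need two known facts on the Ginzburg--Landau energy. Part (a) is due to Jerrard and Soner \cite{JSo}. Part (b) is the first order $\Gamma$-convergence theorem of \cite{AP}, applied in a disc; see also \cite{CJ,LX,JSp}.

\begin{lemma}\label{GL}
Let $\e\to0$ along a sequence.
\begin{enumerate}
\item[(a)] If $\mathcal G_\e(u_\e;\T)\le C|\ln\e|$, then along a subsequence $\curl j(u_\e)\to2\pi\sum_lk_l\delta_{\xi_l}$ in distributions. The sum is finite, $k_l\in\Z\setminus\{0\}$, and $2\pi\sum_l|k_l|\le\liminf\mathcal G_\e(u_\e;\T)/|\ln\e|$.
\item[(b)] If $\mathcal G_\e(u_\e;B_r(\xi))\le C|\ln\e|$ and $\curl j(u_\e)\to2\pi k\delta_\xi$ in $B_r(\xi)$, then
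\[
\liminf\big[\mathcal G_\e(u_\e;B_r(\xi))-2\pi|k|\ln(r/\e)\big]\ \ge\ 
\begin{cases}c_0&\text{if }|k|=1,\\+\infty&\text{if }|k|\ge2.\end{cases}
\]
\end{enumerate}
\end{lemma}

The following identities are classical.

\begin{lemma}\label{pv}
Let $\xi_1,\dots,\xi_n$ be distinct points with degrees $d_i$, and let $\Omega_r=\T\setminus\bigcup_iB_r(\xi_i)$.
\begin{enumerate}
\item[(a)] For $c\in\R^2$ and real $f\in H^1(\T)$,
\[
\lim_{r\to0}\Big[\int_{\Omega_r}|c+\nabla^\perp\psi_\xi+\nabla f|^2-2\pi n\ln\frac1r\Big]=W(\xi)+|c|^2+\|\nabla f\|^2 .
\]
\item[(b)] Let $\Theta$ be smooth and equal, near each $\xi_i$, to a multiple of $|x|^2$ plus an affine function. Let $X=-\nabla^\perp\Theta/(2\pi)$ and $B=\frac12(\nabla X+\nabla X^T)$. Then $B$ vanishes near each $\xi_i$. For $j=m'+\nabla^\perp\psi_\xi$ with $m'\in\R^2$,
\[
2\int B:j\otimes j=\sum_id_i\nabla\Theta(\xi_i)\cdot w_i,\qquad w_i=2m'+2\sum_{k\ne i}d_k\nabla^\perp G(\xi_i-\xi_k).
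\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $\psi_\xi$ is harmonic in $\Omega_r$. Green's formula gives $\int_{\Omega_r}|\nabla\psi_\xi|^2=2\pi n\ln(1/r)+W(\xi)+o(1)$. The normal component of $\nabla^\perp\psi_\xi$ on $\partial\Omega_r$ is bounded and $\int_{\partial\Omega_r}|f|\to0$. Hence the cross term with $\nabla f$ vanishes in the limit. The cross terms with $c$ vanish because gradients have mean zero.

(b) In $\Omega_r$ we have $B:j\otimes j=\dv\big((X\cdot j)j-\frac12|j|^2X\big)$. On $\partial B_r(\xi_i)$, with outer normal $\nu$, we have $j=d_i\nu^\perp/r+w_i/2+O(r)$ and $X\cdot\nu=X(\xi_i)\cdot\nu$. As $r\to0$ this circle contributes $\pi d_i\,w_i\cdot X(\xi_i)^\perp=\frac12d_i\,w_i\cdot\nabla\Theta(\xi_i)$.
\end{proof}

\section{Microscopic structure in two dimensions}\label{secmic}

\subsection{The scattering state}

Let $U\ge0$ be bounded, radial, nonzero and supported in $B_R$. We recall from \cite[Appendix C]{LSSY} that there are a scattering length $\mathfrak a(U)\in(0,R)$ and a radial function $f$ with
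\[
2\Delta f=Uf,\qquad f(x)=\frac{\ln(|x|/\mathfrak a)}{\ln(R/\mathfrak a)}\ \text{ for }|x|\ge R,\qquad 0\le f\le1\ \text{ on }B_R .
\]
The scattering length is nondecreasing in $U$ and depends continuously on a coupling constant. By Gauss's and Newton's theorems,
\begin{equation}\label{scat}
\int Uf=\frac{4\pi}{\ln(R/\mathfrak a)},\qquad f=1+\cK_Uf,\qquad \cK_Uf(x):=\frac1{4\pi}\int\ln\frac{|x-y|}R\,U(y)f(y)\,dy .
\end{equation}

Let $\ell=N^{-\beta}$, where $\beta$ is a large fixed number. Let $\varsigma$ be smooth and even on $\T$, equal to $|x|^2$ for $|x|\le1/4$ and positive elsewhere. Put
\[
v(x)=c_\ell\,\ell^6(\ell^2+\varsigma(x))^{-4},\qquad\int v=1 .
\]
The polynomial tail is chosen to obtain the first of the following bounds:
\begin{equation}\label{vprop}
|x||\nabla v|+|x|^2|\nabla^2v|\le Cv,\qquad\int|x|v\le C\ell,\qquad\sup_y\int\big|\ln|x-y|\big|\,v(x)\,dx\le C\ln N .
\end{equation}
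In particular $\|v\|^2_{H^{-1}}\le C\ln N$.

\subsection{Replacing the potential}

\begin{proposition}\label{replace}
If $\beta$ is large enough, there is $g=g_N$ with $gN=\e^{-2}+o(1)$ such that
\[
H=-\sum_j\Delta_j+g\sum_{j<k}v(x_j-x_k)
\]
satisfies $\|f(H_N)-f(H)\|\le CN^{-1}\|f\|_{C^3}$ for all smooth $f$ supported in $[-\frac12,N^2]$.
\end{proposition}

\begin{proof}
We first assume that $V$ is bounded. No estimate will involve $\|V\|_\infty$, and exponents $C$ in $N^C$ will not depend on $\beta$. Put $R=\ell^{1/2}$, $V^1=V_N$ and $V^2=gv\one_{B_R}$. Both potentials are supported in $B_R$, and $0\le v-v\one_{B_R}\le C\ell^2$.

\emph{Step 1: the coupling.} For $N^{-1}\le g\le N^{-1/2}$ the operator $\cK=\cK_{V^2}$ has norm at most $Cg\ln N\le\frac12$ from $L^\infty(B_R)$ to $L^\infty(B_{1/4})$. By \eqref{scat},
\[
4\pi/\ln(R/\mathfrak a(V^2))=g\,(1+O(g\ln N)).
\]
On the other hand, $\ln(R/\mathfrak a(V^1))=sN+O(\ln N)$. We can therefore choose $g$ with $\mathfrak a(V^2)=\mathfrak a(V^1)$, and then $gN=\e^{-2}+O(\e^{-4}N^{-1}\ln N)$. The two scattering states $f_1,f_2$ agree outside $B_R$.

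\emph{Step 2: one interacting pair.} Let $H_0=-\sum_j\Delta_j$, acting on all of $L^2(\T^N)$. For a pair $I=\{j,k\}$ put $y_I=x_j-x_k$ and $V^i_I=V^i(y_I)$. We claim that
\begin{equation}\label{two}
\|(H_0+V^1_I+1)^{-1}-(H_0+V_I^2+1)^{-1}\|\le CR^{1/2}.
\end{equation}
Fix the total momentum of the pair and the momenta of the other particles. This leaves the operators $-2\Delta+V^i+\mu$, $\mu\ge1$, on functions of $y_I$ which are periodic up to a sign. Let $\psi_i=(-2\Delta+V^i+\mu)^{-1}\omega_i$ with $\|\omega_i\|=1$. We have to bound $\int\bar\psi_1(V^2-V^1)\psi_2$.

The functions $\omega_i'=(-2\Delta+V^i)\psi_i$ have norm at most $1$. Kato's inequality gives $(-2\Delta+V^i+1)|\psi_i|\le|\omega_i|$. Hence $\|\psi_i\|_\infty\le C$ and $\int(V^1+V^2)|\psi_1|\le C$.

The function $h=\psi_2-\cK\psi_2$ is bounded on $B_{1/4}$ and solves $-2\Delta h=\omega_2'$ there. By interior regularity it is bounded in $C^{1/2}(B_{1/8})$. Since $(1-\cK)(\psi_2-h(0)f_2)=h-h(0)$, we get $\psi_2=h(0)f_2+O(R^{1/2})$ on $B_R$. Finally $(V^2-V^1)f_2=(-2\Delta+V^1)(f_1-f_2)$, so
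\[
\int\bar\psi_1(V^2-V^1)f_2=\int\overline{\omega_1'}\,(f_1-f_2)=O(R).
\]
This proves \eqref{two}.

\emph{Step 3: all pairs.} Let $\mathcal R_i=(H_0+\sum_IV_I^i+1)^{-1}$ and $\Psi_i=\mathcal R_i\Xi_i$ with $\|\Xi_i\|=1$. Then
\[
\langle\Xi_1,(\mathcal R_1-\mathcal R_2)\Xi_2\rangle=\sum_I\langle\Psi_1,(V_I^2-V_I^1)\Psi_2\rangle .
\]
Let $r=R^{1/10}$. Let $0\le\zeta\le1$ be a smooth cutoff on the scale $r$, equal to $1$ on $B_r$ and to $0$ outside $B_{2r}$. Put $\chi_I=\prod_{I'\ne I}(1-\zeta(y_{I'}))$, and insert $1=\chi_I^2+(1-\chi_I^2)$ in the term with index $I$.

Only the pair $I$ interacts on the support of $\chi_I$, and $\|\Psi_i\|_{H^1}\le1$. Hence $\|(H_0+V_I^i+1)\chi_I\Psi_i\|\le N^Cr^{-2}$. By \eqref{two}, the terms with $\chi_I^2$ are at most $N^Cr^{-4}R^{1/2}=N^Cr$.

The remaining terms are bounded by at most $N^C$ integrals
\[
\int V_I^i\,Z\,|\Psi_1||\Psi_2|,\qquad Z=\zeta(y_I)\zeta(y_{I'}),\quad I'\ne I .
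\]
We treat $i=1$; the other case is the same. By Kato's inequality, $|\Psi_i|\le\Gamma_i:=(H_0+1)^{-1}|\Xi_i|$ and $V_I^1|\Psi_1|\le|\Xi_1|+\Delta|\Psi_1|$. Testing the last inequality with $Z\Gamma_2$ bounds the integral by
\[
\|Z\Gamma_2\|+\|\one_{\operatorname{supp}Z}\Gamma_1\|\,\|\Delta(Z\Gamma_2)\| .
\]
The functions $\Gamma_i$ are bounded in $H^2$. In the four real variables $(y_I,y_{I'})$ the support of $Z$ has measure $O(r^4)$. The embeddings $H^2\subset L^8$ and $H^1\subset L^4$ in these variables give $\|\one_{\operatorname{supp}Z}\Gamma_i\|\le Cr^{3/2}$ and $\|\nabla Z\cdot\nabla\Gamma_2\|\le C$. Thus $\|\Delta(Z\Gamma_2)\|\le Cr^{-1/2}$, and the integral is at most $Cr$. Adding the tail of $v$, we obtain
\begin{equation}\label{res}
\|(H_N+1)^{-1}-(H+1)^{-1}\|\le CN^C\ell^{1/20}.
\end{equation}

\emph{Step 4.} For unbounded $V$ apply \eqref{res} to $\min(V,k)$. The scattering lengths of these potentials stay in a compact subset of $(0,\infty)$, so all estimates are uniform in $k$. As $k\to\infty$ the resolvents converge strongly, by monotone convergence of forms \cite{Sim}. We let $g$ be a limit point of the corresponding couplings, and \eqref{res} persists.

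Finally, write $f(\lambda)=\tilde f((\lambda+1)^{-1})$. The function $\tilde f$ is supported in $(0,2]$ and $\|\tilde f\|_{C^3}\le N^C\|f\|_{C^3}$. Fourier inversion gives $\|\tilde f(A)-\tilde f(A')\|\le C\|\tilde f\|_{C^3}\|A-A'\|$ for bounded self-adjoint $A,A'$. The claim follows for large $\beta$.
\end{proof}

\section{Proof of the Theorem}\label{secproof}

Let $f_0$ be a smooth cutoff which equals $1$ on $[0,N(E_N+\delta)]$ and vanishes above $N(E_N+2\delta)$. Apply Proposition \ref{replace} to $f_0(\lambda)$ and to $e^{-it\lambda}f_0(\lambda)$. We see that \eqref{H2} holds for $H_N$ if and only if it holds for $H$, and that in this case $\|e^{-itH_N}\Psi_0-e^{-itH}\Psi_0\|\to0$. The hypotheses and conclusions of the theorem are stable under changes of the state by $o(1)$ in norm. It is therefore enough to prove the theorem for $H$.

From now on $b=gN$, and we redefine $\e=b^{-1/2}$. This changes $E_N$ by $o(1)$.

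\subsection{Choosing the functional}

We measure the energy in the frame of the mean flow and subtract the bulk term:
\[
\hE=\frac HN-2\cJ(m)+|m|^2-\frac b2=\frac1N\sum_j(p_j-m)^2+\frac gN\sum_{j<k}v(x_j-x_k)-\frac b2 .
\]
The operators $H$, $\cJ(m)$ and $\hE$ commute. The classical counterpart of $\hE$ is
\[
\cE(u)=\int|(\nabla-im)u|^2+b\,\cP(|u|^2),\qquad
\cP(\rho)=\begin{cases}\frac12(\rho-1)^2&\text{if }\rho\le2,\\ \rho-\frac32&\text{if }\rho\ge2.\end{cases}
\]
We put $E=n(2\pi\ln(1/\e)+c_0)+W(z(0))$. Note that $0\le E\le C\ln N$.

Choose $r_0\le1/16$ such that the points $z_i(t)$ stay at mutual distance at least $8r_0$. Let $0\le\zeta\le1$ be smooth, equal to $1$ on $B_{r_0}$ and supported in $B_{2r_0}$. Let $F_i(t)=\nabla_iW(z(t))$. The large constant $\Lambda$ will be fixed in Section \ref{secclass}.

\begin{definition}\label{defL}
Put
\[
\Theta_t(x)=\sum_id_i\,\zeta(x-z_i)\Big[\Lambda\big(|x-z_i|^2-4r_0^2\big)-F_i\cdot(x-z_i)\Big],\qquad z_i=z_i(t),
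\]
and $X_t=-\nabla^\perp\Theta_t/(2\pi)$, $B_t=\frac12(\nabla X_t+\nabla X_t^T)$. Let $q_t$ be the solution of $\Delta q_t=-2\dv(B_tj_t)$ with mean zero. We define
\[
\widehat L_t=\cJ(X_t)+\frac1N\sum_jq_t(x_j)+4n\Lambda r_0^2,\qquad \alpha_t(u)=\cE(u)-E+L_t(u),
\]
where $L_t(u)$ is the symbol of $\widehat L_t$.
\end{definition}

The matrix $B_t$ vanishes on the discs $B_{r_0}(z_i(t))$, so $q_t$ is smooth. We have $\int X_t\cdot j=\frac1{2\pi}\int\Theta_t\curl j$. For vortices at $z_i+y_i$ with small $y_i$, this gives $L_t\approx\sum_i(\Lambda|y_i|^2-F_i\cdot y_i)$. The linear term cancels the first order change of $W$ in $\alpha_t$. The function $q_t$ will cancel the coupling of the vortices to sound waves.

Since $\dv X_t=0$, a direct computation gives
\begin{equation}\label{S}
\widehat S_t:=\partial_t\widehat L_t+i[H,\widehat L_t]=\frac1N\sum_j(\mathsf s_t)_j-\frac gN\sum_{j<k}w_t(x_j,x_k),
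\end{equation}
where, with $Y_t=\partial_tX_t+2\nabla q_t$,
\[
\mathsf s_t=2p\cdot B_tp+\tfrac12(Y_t\cdot p+p\cdot Y_t)+\partial_tq_t,\qquad w_t(x,y)=(X_t(x)-X_t(y))\cdot\nabla v(x-y).
\]
The kernel $w_t$ is symmetric. By \eqref{vprop} and $\dv X_t=0$,
\begin{equation}\label{w}
|w_t(x,y)|\le Cv(x-y),\qquad\int w_t(x,y)\,dy=0 .
\end{equation}
We put $S_t(u)=\langle u,\mathsf s_tu\rangle$. The shape of $\cP$ and the Cauchy--Schwarz inequality give, with $\cE=\cE(u)$,
\begin{equation}\label{elem}
\begin{gathered}
\big\||u|-1\big\|^2\le C\e^2\cE,\qquad\big\||u|^2-1\big\|_1\le C(\e\sqrt\cE+\e^2\cE),\\
|L_t(u)|\le C(1+\sqrt\cE+\e\cE),\qquad|S_t(u)|\le C(1+\cE).
\end{gathered}
\end{equation}

The proof rests on two lemmas, both proved in Section \ref{secest}. The first concerns classical fields and involves no dynamics.

\begin{lemma}\label{classical}
If $\Lambda$ is large enough, there is a constant $C_0$ with the following properties.
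\begin{enumerate}
\item[(a)] $|S_t(u)|\le C_0\alpha_t(u)+o(1)$, uniformly in $t\in[0,T]$ and in $u\in H^1(\T)$ with $L_t(u)\le1$.
\item[(b)] If $L_t(u_N)\le1$ and $\limsup\alpha_t(u_N)\le0$, then $j(u_N)\to j_t$ in distributions and $|\langle\varphi_t,u_N\rangle|\to1$.
\end{enumerate}
\end{lemma}

In particular $\alpha_t\ge-o(1)$ on $\{L_t\le1\}$, so we may enlarge $C_0$.

The second lemma relates quantum states to classical fields. We call a sequence of smooth $\Phi\in L^2_s(\T^N)$ \emph{admissible} if $\|\Phi\|\le C$ and $\langle\hE\rangle_\Phi\le C\ln N$.

\begin{lemma}\label{quantum}
For every $K\in[K_0,2K_0]$ and every smooth $\Phi\in L_s^2(\T^N)$ there is a positive measure $\mu=\mu_{\Phi,K}$ on $PL^2(\T)$, of mass $\|\Phi\|^2$, such that the following holds.
\begin{enumerate}
\item[(a)] $\int|u\rangle\langle u|\,d\mu=P\gamma^{(1)}_\Phi P+N^{-1}\|\Phi\|^2P$.
\item[(b)] $\langle\hE\rangle_\Phi\ge(1-\eta)\int\cE\,d\mu-C\eta\|\Phi\|^2$ and $\|\nabla_1\Phi\|^2\le C\langle\hE+1\rangle_\Phi$.
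\item[(c)] Let $\Phi$ be admissible and let $\widehat A$ be a first order observable. Then $\langle\widehat A\rangle_\Phi=\int A\,d\mu+O(\eta)$. For every $f$ with $f'\in C_c^\infty(\R)$,
\[
\Big|\,\|f(\widehat A)\Phi\|-\|f(A)\|_{L^2(\mu)}\Big|\le C_f\,\eta^{1/2}.
\]
\item[(d)] There is $\tau_0>0$ with the following property. If $0\le\tau\le\tau_0$, $t\in[0,T]$ and $\Phi$ is admissible, then for some $K\in[K_0,2K_0]$,
\[
\langle\hE-\tau\widehat S_t\rangle_\Phi\ge\int(\cE-\tau S_t)\,d\mu-o(1).
\]
\end{enumerate}
\end{lemma}

By (c), a first order observable converges in probability in admissible states if and only if its symbol converges in $\mu$-measure.

\subsection{Establishing the Gr\"onwall estimate}

By \eqref{H1} we have $\cJ(m)\to|m|^2$ in probability. Together with \eqref{H2} this gives a sequence $\delta_N\to0$, with $\delta_N\ge1/\ln N$, such that $\|\one(\hE>E+\delta_N)\Psi_0\|\to0$. After a change of $\Psi_0$ by $o(1)$ we may thus assume that
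\begin{equation}\label{cut}
\Psi_t=\one(\hE\le E+\delta_N)\Psi_t\qquad\text{for all }t .
\end{equation}
Now $\Psi_t$ is a finite sum of smooth eigenfunctions, which justifies the differentiations below.

We enlarge $C_0$ so that $\tau=1/C_0\le\tau_0$ and, by \eqref{elem},
\begin{equation}\label{crude}
\alpha_t(u)-\tau S_t(u)\ge-C\ln N\qquad\text{for all }u .
\end{equation}
Fix $0<\lambda_0\le e^{-C_0T}/4$ and put
\[
\lambda(t)=\lambda_0e^{C_0t},\qquad M_t=\widehat L_t/\lambda(t).
\]
Choose a real $\chi_0\in C_c^\infty((1,2))$ with $\|\chi_0\|_2=1$, and write $\chi_0(y)=\int\hat\chi_0(\sigma)e^{i\sigma y}d\sigma$. To use \eqref{flow} we restrict the frequencies:
\[
\chi(y)=\int_{-N}^N\hat\chi_0(\sigma)e^{i\sigma y}\,d\sigma,\qquad \Upsilon(y)=\int_{-\infty}^y\chi^2 .
\]
Then $0\le\Upsilon\le1$ and $\Upsilon\le C/N$ on $(-\infty,1]$. On $[2,\infty)$ we have $|\chi|+(1-\Upsilon)\le C/N$. The quantity to be controlled is $\langle\Upsilon(M_t)\rangle_{\Psi_t}$.

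Put $h=\hE+b/2+1\ge1$ and
\[
\dot M_t=\partial_tM_t+i[H,M_t]=\lambda(t)^{-1}(\widehat S_t-C_0\widehat L_t).
\]
Commuting with a first order observable does not raise the order of a one-body differential operator, and it gains a factor $1/N$. By \eqref{vprop}, one or two such commutators with the interaction are bounded by the interaction itself, with the same gain. Hence
\begin{equation}\label{comm}
\pm i[M_t,h]\le\frac CNh,\qquad\pm i[M_t,\dot M_t]\le\frac CNh .
\end{equation}
The first inequality implies, for $|\sigma|\le2N$,
\begin{equation}\label{comm2}
\|h^{1/2}e^{i\sigma M_t}h^{-1/2}\|\le C,\qquad\|h^{-1/2}[h,e^{i\sigma M_t}]h^{-1/2}\|\le C|\sigma|/N .
\end{equation}

\begin{lemma}\label{local}
Let $\Phi=f(M_t)\Psi_t$, where $f=\chi$ or $f=1-\Upsilon$. Then $\langle\hE-E\rangle_\Phi\le o(1)$, so that $\Phi$ is admissible. For every $K\in[K_0,2K_0]$ we have $\mu_{\Phi,K}(L_t>3\lambda(t))\le C\eta$.
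\end{lemma}

\begin{proof}
We can write
\begin{equation}\label{four}
f(y)=f(0)+\int\widehat{f'}(\sigma)\,\frac{e^{i\sigma y}-1}{i\sigma}\,d\sigma ,
\end{equation}
where $\widehat{f'}$ is supported in $[-2N,2N]$ and bounded in $L^1$. By \eqref{comm2}, $\|h^{-1/2}[h,f(M_t)]h^{-1/2}\|\le C/N$.

We now use the argument of Davis and Kahan \cite{DK}. Let $h_0=E+\delta_N+b/2+1\le Cb$, and put $\Pi_0=\one(h\le h_0)$, $\Pi=\one(h>h_0+\delta_N)$ and $Z=\Pi f(M_t)\Pi_0$. Then
\[
h^{1/2}Z=h^{-1/2}\Pi[h,f(M_t)]\Pi_0+(h^{-1}\Pi)(h^{1/2}Z)(h\Pi_0).
\]
The last term has norm at most $\frac{h_0}{h_0+\delta_N}\|h^{1/2}Z\|$. Therefore $\|h^{1/2}Z\|\le Cb^{3/2}/(N\delta_N)\to0$. By \eqref{cut},
\[
\langle\hE-E\rangle_\Phi\le2\delta_N\|\Phi\|^2+\|h^{1/2}Z\|^2\to0 .
\]
Since $\|\one(M_t\ge2)\Phi\|\le C/N$, the last claim follows from Lemma \ref{quantum}(c), applied to a smooth step between $2$ and $3$.
\end{proof}

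\begin{lemma}\label{gronwall}
For fixed $\lambda_0$ we have $\frac d{dt}\langle\Upsilon(M_t)\rangle_{\Psi_t}\le o(1)$.
\end{lemma}

\begin{proof}
We drop the index $t$. Use \eqref{four} for $\Upsilon$, Duhamel's formula and $\Upsilon'=\chi^2$. With $\sigma=\sigma_1+\sigma_2$, the derivative equals
\[
\iint_{[-N,N]^2}\hat\chi_0(\sigma_1)\hat\chi_0(\sigma_2)\int_0^1\big\langle e^{i\theta\sigma M}\dot Me^{i(1-\theta)\sigma M}\big\rangle_\Psi\,d\theta\,d\sigma_1d\sigma_2 .
\]
By \eqref{comm} and \eqref{comm2}, the expectation differs from $\langle e^{i\sigma_1M}\dot Me^{i\sigma_2M}\rangle_\Psi$ by at most $C(|\sigma_1|+|\sigma_2|)\langle h\rangle_\Psi/N$. With $\Phi=\chi(M)\Psi$ we obtain
\begin{equation}\label{der}
\frac d{dt}\langle\Upsilon(M)\rangle_\Psi=\lambda(t)^{-1}\langle\widehat S-C_0\widehat L\rangle_\Phi+O(b/N).
\end{equation}
Choose $K$ as in Lemma \ref{quantum}(d). By parts (c) and (d) of that lemma,
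\[
\langle\hE-E+\widehat L-\tau\widehat S\rangle_\Phi\ge\int(\alpha-\tau S)\,d\mu-o(1).
\]
On $\{L\le1\}$ the integrand is at least $-o(1)$, by Lemma \ref{classical}(a). The complement has measure at most $C\eta$, by Lemma \ref{local}, and there we use \eqref{crude}. Since $\eta\ln N\to0$,
\[
\langle\widehat S-C_0\widehat L\rangle_\Phi\le C_0\langle\hE-E\rangle_\Phi+o(1)\le o(1).
\]
Together with \eqref{der} this proves the lemma.
\end{proof}

\subsection{Proof of part (a)}

The state $\Psi_0$ is admissible. By \eqref{H1} and Lemma \ref{quantum}(c), in $\mu_{\Psi_0,K_0}$-measure,
\[
\int X_0\cdot j(u)\to\sum_id_i\Theta_0(z_i(0))=-4n\Lambda r_0^2 .
\]
By Lemma \ref{quantum}(b) and \eqref{elem}, $\int q_0|u|^2\to0$ in measure. Hence $L_0(u)\to0$ in measure, and $\widehat L_0\to0$ in probability. It follows that $\langle\Upsilon(M_0)\rangle_{\Psi_0}\to0$. By Lemma \ref{gronwall}, $\langle\Upsilon(M_t)\rangle_{\Psi_t}\to0$ for every $t\le T$.

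Fix $t$, and let $\Phi=(1-\Upsilon(M_t))\Psi_t$ and $\mu=\mu_{\Phi,K_0}$. Then $\|\Phi-\Psi_t\|\to0$. Lemmas \ref{local} and \ref{quantum}(b) give $\int(\cE-E)\,d\mu\le o(1)$. The set $\{L_t>3\lambda(t)\}$ has measure at most $C\eta$, and $\cE-E\ge-C\ln N$ on it. Therefore
\[
\int_{\{L_t\le3\lambda(t)\}}\alpha_t\,d\mu\le3\lambda(t)+o(1),
\]
and the integrand is at least $-o(1)$.

This holds for every small $\lambda_0$, so we may let $\lambda_0\to0$ slowly with $N$. We obtain admissible states $\Phi$ with $\|\Phi-\Psi_t\|\to0$ for which $\mu(L_t>1)\to0$ and $\alpha_t\to0$ in measure. By Lemma \ref{classical}(b), for every smooth $X$,
\[
\int X\cdot j(u)\to\int X\cdot j_t\quad\text{and}\quad|\langle\varphi_t,u\rangle|\to1\qquad\text{in $\mu$-measure.}
\]
The first limit and Lemma \ref{quantum}(c) give the statement on $\cJ(X)$. The second limit, Lemma \ref{quantum}(a) and $P\varphi_t\to\varphi_t$ give $\langle\varphi_t,\gamma^{(1)}_{\Psi_t}\varphi_t\rangle\to1$. For a density matrix this implies convergence to $|\varphi_t\rangle\langle\varphi_t|$ in trace norm. \qed

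\section{Rigorous estimates}\label{secest}

\subsection{The classical field and the current}\label{secfield}

We prove Lemma \ref{quantum} in this subsection and the next. Regard $\Phi$ as a vector in Fock space, with annihilation operators $a_k$, $k\in2\pi\Z^2$. Adjoin $D$ independent bosonic modes $\fb_k$, $|k|\le K$, with vacuum $\Omega$, and put $\tP=\Phi\otimes\Omega$. The operators
\[
u_k=N^{-1/2}(a_k+\fb_k^*),\qquad|k|\le K,
\]
are normal and commute with each other and with their adjoints. They also commute with $a_k$ and $a_k^*$ for $|k|>K$. We set $u(x)=\sum_{|k|\le K}u_ke^{ik\cdot x}$ and define $\mu$ as the joint spectral measure of the $u_k$ in $\tP$. Since
\begin{equation}\label{ustar}
u_k^*\tP=N^{-1/2}a_k^*\tP,
\end{equation}
part (a) follows from the commutation relations.

Let $\cN_+=\sum_{|k|>K}a_k^*a_k$. Then
\begin{equation}\label{Nplus}
\langle\cN_+\rangle_\Phi\le NK^{-2}\|Q_1\nabla_1\Phi\|^2 .
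\end{equation}

We next prove (c), using the bound $\|\nabla_1\Phi\|^2\le C\ln N$ from (b). The proof of (b) below does not use (c). We may assume $c=0$, so that $\widehat A=N^{-1}\sum l_{kk'}a_k^*a_{k'}$ for a first order differential operator $l$.

Let $\Phi'$ be a second $N$-particle vector with $\|\Phi'\|\le C$ and $\|\nabla_1\Phi'\|^2\le C\ln N$. Let $\mathsf F$ be a function of $u$ with $|\mathsf F|=1$. We claim that
\begin{equation}\label{bil}
\big|\langle\mathsf F\tP,(\widehat A-A(u))\tP'\rangle\big|\le C\eta .
\end{equation}
By (a), $\int\|lu\|^2d\mu\le C\ln N$ for both vectors. We split $l$ into four blocks.

\emph{The block $PlP$.} By \eqref{ustar}, $A(u)\tP'$ is the contribution of this block plus
\[
N^{-1}\operatorname{tr}(PlP)\,\tP'+N^{-1}\sum_{|k|,|k'|\le K}l_{kk'}\fb_{k'}^*a_k^*\tP' .
\]
Since $\|lP\|\le CK$, this remainder has norm at most $C(K^3/N+K/\sqrt N)$.

\emph{The block $PlQ$.} By \eqref{ustar} it contributes $N^{-1/2}\sum_{|k|>K}\langle(lu)_k\mathsf F\tP,a_k\tP'\rangle$. By the Cauchy--Schwarz inequality and \eqref{Nplus}, this is at most $CK^{-1}\ln N$.

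\emph{The block $QlP$.} Write $a_{k'}=\sqrt Nu_{k'}-\fb_{k'}^*$ for $|k'|\le K$, and move $a_k^*$ to the left of the scalar product. The term with $u_{k'}$ is bounded as before, with the two vectors exchanged. The term with $\fb^*_{k'}$ is at most
\[
CN^{-1}\langle\cN_+\rangle_\Phi^{1/2}\,\|QlP\|_{\rm HS}\le CK^2/\sqrt N .
\]

\emph{The block $QlQ$.} We have $\pm QlQ\le CK^{-1}Qp^2$, and $\mathsf F$ commutes with the second quantization of $Qp^2$. The contribution is at most $CK^{-1}\ln N$.

By \eqref{par} these bounds prove \eqref{bil}. The choice $\mathsf F=1$, $\Phi'=\Phi$ gives the first claim of (c).

Next take $\mathsf F=e^{i\sigma A(u)}$ and $\Phi'=e^{i\sigma\widehat A}\Phi$, which is allowed for $|\sigma|\le N$ by \eqref{flow}. Then \eqref{bil} bounds the derivative of $\langle e^{i\sigma A(u)}\tP,e^{i\sigma\widehat A}\tP\rangle$ in $\sigma$. Hence
\[
\big\|(e^{i\sigma\widehat A}-e^{i\sigma A(u)})\tP\big\|^2\le C\eta|\sigma| .
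\]
For $|\sigma|>N$ this inequality is trivial. Inserting it into \eqref{four} gives $\|(f(\widehat A)-f(A(u)))\tP\|\le C_f\eta^{1/2}$, which completes the proof of (c).

\subsection{Energy estimates}

\begin{lemma}\label{inter}
Let $U(x,y)$ be symmetric, with $0\le U(x,y)\le2v(x-y)$ and $\int U(x,y)\,dy=1$. Then, for $\|\Phi\|=1$,
\[
\Big\langle\frac gN\sum_{j<k}U(x_j,x_k)\Big\rangle_\Phi-\frac b2\ \ge\ (1-\eta)\,b\iint\cP(|u|^2)\,dx\,d\mu-C\eta\big(1+\|Q_1\nabla_1\Phi\|^2\big).
\]
\end{lemma}

\begin{proof}
Decompose the annihilation operator at the point $x$ as
\[
a_x=\sqrt Nu(x)+r_x,\qquad r_x=c_x-\fb^*(x),
\]
where $c_x=\sum_{|k|>K}a_ke^{ik\cdot x}$ and $\fb^*(x)=\sum_{|k|\le K}\fb_k^*e^{ik\cdot x}$. The operators $u(x)$ and $r_y$ commute, and $\int\|r_x\tP\|^2dx=\langle\cN_+\rangle_\Phi+D$. By \eqref{par} and \eqref{Nplus},
\begin{equation}\label{small}
\frac bN\big(\langle\cN_+\rangle_\Phi+D\big)\le C\eta^4\big(1+\|Q_1\nabla_1\Phi\|^2\big).
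\end{equation}

The interaction equals $\frac b{2N^2}\iint U\|a_xa_y\tP\|^2$. Put
\[
\rho=|u|^2,\qquad\varrho=\min(\rho,2),\qquad\psi=\varrho\,u^2/\rho ,
\]
with $\psi=0$ where $u=0$. We use
\[
\|a_xa_y\tP\|^2\ge2N\operatorname{Re}\langle\psi(x)\tP,a_xa_y\tP\rangle-N^2\|\psi(x)\tP\|^2
\]
and expand $a_xa_y$. In the terms containing $u$, we move all functions of $u$ to the same point as the remaining factor. For this we use that $\psi\bar u=\varrho u$ is a Lipschitz function of $u$, that $|\psi|\le2$, and that $|u(x)-u(y)|\le CK^2|x-y|\,\|u\|$. By \eqref{vprop} and $\int\|u\|^2d\mu\le2$, the total error is $O(N^2\ell)$.

We also write $-\frac b2=\frac b2-\frac bN\int\|a_x\tP\|^2dx$ and expand. Since $\varrho\rho-\frac12\varrho^2-\rho+\frac12=\cP(\rho)$, the left side of the lemma is at least
\begin{multline*}
b\iint\cP(\rho)\,dx\,d\mu+\frac{2b}{\sqrt N}\operatorname{Re}\int\big\langle(\varrho-1)u(x)\tP,r_x\tP\big\rangle\,dx\\
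+\frac bN\operatorname{Re}\iint U(x,y)\langle\psi(x)\tP,r_xr_y\tP\rangle\,dx\,dy-\frac bN\big(\langle\cN_+\rangle_\Phi+D\big)-CN^2\ell .
\end{multline*}
We have $(\varrho-1)^2\rho\le4\cP(\rho)$. Hence the modulus of the second term is at most
\[
\eta b\iint\cP(\rho)\,dx\,d\mu+\frac{4b}{\eta N}\big(\langle\cN_+\rangle_\Phi+D\big).
\]
In the third term, the parts containing $\fb^*$ are at most $CbN^{-1}(\langle\cN_+\rangle_\Phi+D)$. Indeed, $\|\fb^*(x)\fb^*(y)\Omega\|\le\sqrt2D$ and $\|c_x\fb^*(y)\tP\|=\sqrt D\|c_x\Phi\|$. All these errors are covered by \eqref{small}.

It remains to treat $c_xc_y$. The operators $c_x$ and $c_x^*$ commute with $u$, so we can fix $u$ and consider a vector $\Xi$ in the Fock space of the modes $|k|>K$. The kernel $\omega(x,y)=U(x,y)\bar\psi(x)$ has operator norm at most $2$. Let $\omega_k(y)=\int\omega(x,y)e^{ik\cdot x}dx$ and $T_k=\int\omega_k(y)c_y\,dy$. Then
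\[
\Big|\iint\omega\,\langle\Xi,c_xc_y\Xi\rangle\Big|\le\sum_{|k|>K}\|T_k^*\Xi\|\|a_k\Xi\|\le\sum_{|k|>K}\big(\|T_k\Xi\|+\|\omega_k\|\|\Xi\|\big)\|a_k\Xi\| .
\]
Here $\sum_k\|T_k\Xi\|^2\le4\langle\cN_+\rangle_\Xi$. Since $|\omega|\le4v$ and the kernel of $(1-\Delta)^{-1}$ is positive,
\[
\sum_{|k|>K}|k|^{-2}\|\omega_k\|^2\le C\int\|\omega(\cdot,y)\|_{H^{-1}}^2dy\le C\ln N .
\]
After integration over $u$, the contribution of $c_xc_y$ is at most
\[
\frac{2b}N\langle\cN_+\rangle_\Phi+Cb\sqrt{\frac{\ln N}N}\,\|Q_1\nabla_1\Phi\|\le C\eta\big(1+\|Q_1\nabla_1\Phi\|^2\big),
\]
where we used \eqref{par} and \eqref{small}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{quantum}(b) and (d)]
The operator $(p-m)^2$ commutes with $P$, and $\operatorname{tr}P(p-m)^2\le CK^4\le CN\eta$. Part (a) and Lemma \ref{inter} with $U=v$ give, for $\|\Phi\|=1$,
\[
\langle\hE\rangle_\Phi\ge(1-\eta)\int\cE\,d\mu+\tfrac12\|Q_1\nabla_1\Phi\|^2-C\eta .
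\]
Since $\|P_1\nabla_1\Phi\|^2\le\int\|\nabla u\|^2d\mu\le2\int\cE\,d\mu+C$, part (b) follows.

For (d), note that by \eqref{S} the operator $\hE-\tau\widehat S_t$ has the one-body part $\mathsf T=(p-m)^2-\tau\mathsf s_t$ and the interaction $U=v+\tau w_t$. By \eqref{w}, $U$ satisfies the assumptions of Lemma \ref{inter} if $\tau_0$ is small. For small $\tau_0$ we also have $Q\mathsf TQ\ge0$. By (a),
\[
\langle(P\mathsf TP)_1\rangle_\Phi=\int\langle u,\mathsf Tu\rangle\,d\mu+O(K^4/N).
\]
For the off-diagonal blocks we use that
\[
|(\mathsf s_t)_{kk'}|\le C(1+|k-k'|)^{-5}(1+|k|)(1+|k'|).
\]
Averaging $P\mathsf s_tQ+Q\mathsf s_tP$ over $K\in[K_0,2K_0]$ multiplies this matrix element by a number in $[0,|k-k'|/K_0]$. By the Schur test, the average is bounded as a form by $CK_0^{-1}(1+p^2)$. Hence there is a $K$ for which the off-diagonal blocks contribute at least $-CK_0^{-1}\ln N$.

By (b) and admissibility, $\int\cE\,d\mu$ and $\|\nabla_1\Phi\|^2$ are at most $C\ln N$. The remaining errors from Lemma \ref{inter} are therefore $O(\eta\ln N)$.
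\end{proof}

\subsection{Estimates for the functional $\alpha$}\label{secclass}

We prove Lemma \ref{classical}. We first choose the constants. Pick $r_1\le r_0/2$ so small that the following holds. Let $\xi_1,\dots,\xi_n$ be distinct points with degrees $\pm1$, each within distance $r_1$ of some $z_i(t)$ of the same degree. If two of them are near the same $z_i(t)$, then
\begin{equation}\label{double}
W(\xi)\ge W(z(t))+2 .
\end{equation}
Such an $r_1$ exists. Points of opposite degree are at least $r_0$ apart and $G$ is bounded above, so $W(\xi)\ge-4\pi\ln(2r_1)-C$.

Let $F_*=\max_{i,t}|F_i(t)|$. We choose $\Lambda$ with
\begin{equation}\label{Lam}
nF_*^2\le4\Lambda,\qquad\Lambda r_1^2-2r_0F_*\ge3,\qquad\Lambda\ge1+\sup\|\nabla^2W(\xi)\|,
\end{equation}
where the supremum is over all $\xi$ with $|\xi_i-z_i(t)|\le r_0/2$ for all $i$ and some $t$.

Consider sequences $t_N\to t$ and $u_N$ with $L_{t_N}(u_N)\le1$. We drop the index $t_N$ from $L$, $S$ and $\alpha$. For (a) it suffices to find a subsequence along which
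\begin{equation}\label{goal}
\liminf\big(C_0\alpha(u_N)-|S(u_N)|\big)\ge0,
\end{equation}
with $C_0$ independent of the sequence. We pass to subsequences without comment. The letter $C'$ denotes constants that may depend on the sequence, while $C$ may not.

\emph{Step 1: large energy.} If $\cE(u_N)\ge2\pi(n+\frac12)|\ln\e|$, then \eqref{elem} gives $\cE(u_N)\le C\alpha(u_N)$ and $|S(u_N)|\le C\cE(u_N)$. Thus \eqref{goal} holds and $\alpha(u_N)\to\infty$. From now on we assume $\cE(u_N)\le2\pi(n+\frac12)|\ln\e|$.

\emph{Step 2: location of the vortices.} Replacing $u_N$ by $u_N\min(1,|u_N|^{-1})$ does not increase the energy density. By \eqref{elem} it changes $j(u_N)$ by $o(1)$ in $L^1$. For the truncated function the potential is the one in $\mathcal G_\e$. On a disc, the constant $m$ is removed by the factor $e^{-im\cdot x}$. This factor does not change the limit of $\curl j$, because $|u_N|^2\to1$ in $L^1$. Hence Lemma \ref{GL} applies to $\cE$, and
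\[
\curl j(u_N)\to2\pi\sum_lk_l\delta_{\xi_l},\quad\sum_l|k_l|\le n,\qquad L(u_N)\to\sum_lk_l\Theta_t(\xi_l)+4n\Lambda r_0^2 .
\]
We write the last limit as a sum of $n$ terms. A unit vortex of degree $d$ at $\xi$, counted with multiplicity, contributes $d\,\Theta_t(\xi)+4\Lambda r_0^2$. Each missing vortex contributes $4\Lambda r_0^2$.

If $d=d_i$ and $y=\xi-z_i(t)\in B_{2r_0}$, the term is at least $\Lambda|y|^2-F_*|y|$. In all other cases it is at least $4\Lambda r_0^2-2r_0F_*$. By \eqref{Lam}, every term is at least $-1/n$. It is at least $3$ unless it belongs to a vortex within distance $r_1$ of a $z_i(t)$ of the same degree. Since $L(u_N)\le1$, all $n$ terms are of this last kind. In particular $\sum_l|k_l|=n$ and $\lim L(u_N)\ge-1$.

For small $r\le r_0/4$ let $\Omega_r=\T\setminus\bigcup_lB_r(\xi_l)$. By Lemma \ref{GL}(b), the part of $\cE(u_N)$ in the discs satisfies
\begin{equation}\label{core}
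\liminf\big[\cE(u_N;\T\setminus\Omega_r)-2\pi n\ln(r/\e)\big]\ge nc_0 .
\end{equation}
The left side is infinite unless all $|k_l|=1$. The set $\mathcal A=\{x:\min_i|x-z_i(t)|\ge7r_0/8\}$ lies in $\Omega_r$ and contains the support of $B_{t_N}$ for large $N$.

Let $\mathcal X_N=\cE(u_N)-E$ be the excess energy. By \eqref{core} it is bounded below. Let $f$ be smooth and real, or range over a bounded set of such functions. The bound \eqref{core} also holds for $e^{\pm if}u_N$, and
\[
\cE(e^{\pm if}u_N)=\cE(u_N)\pm2\int\nabla f\cdot\big(j(u_N)-m|u_N|^2\big)+\int|\nabla f|^2|u_N|^2 .
\]
Therefore, with $C'$ independent of $f$,
\begin{equation}\label{gauge}
2\Big|\int\nabla f\cdot j(u_N)\Big|\le\mathcal X_N+C'+\|\nabla f\|^2+o(1).
\end{equation}

\emph{Step 3: unbounded excess.} Suppose $\mathcal X_N\to\infty$. By \eqref{core}, $\int_{\mathcal A}|\nabla u_N|^2\le2\mathcal X_N+C'$. The term $\int\partial_tX\cdot j(u_N)$ in $S$ involves only $\curl j(u_N)$ and is bounded. The term with $\nabla q$ is controlled by \eqref{gauge}. Hence $|S(u_N)|\le C\mathcal X_N+C'$, while $\alpha(u_N)\ge\mathcal X_N-2$. Again \eqref{goal} holds and $\alpha(u_N)\to\infty$.

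\emph{Step 4: bounded excess.} Now there are $n$ distinct vortices $\xi_l$ of degree $\pm1$. By \eqref{core}, $u_N$ is bounded in $H^1(\Omega_r)$ for every $r$. It converges weakly there, and strongly in $L^2(\T)$, to a function $u$ with $|u|=1$.

The currents $j(u_N)$ are bounded in the sense of distributions. For the curl this is Step 2, and for the divergence it is \eqref{gauge}. For the mean, write a constant field as a gradient plus a field which vanishes near the $\xi_l$. So $j(u_N)$ converges to a distribution $j$, which equals $j(u)$ away from the $\xi_l$. Rescaling $f$ in \eqref{gauge} gives $|\langle j,\nabla f\rangle|\le C'\|\nabla f\|$. By the Hodge decomposition,
\[
j=j'+\nabla\phi,\qquad j'=m'+\nabla^\perp\psi_\xi,\qquad m'\in\R^2,\quad\phi\in H^1(\T).
\]
Let $\vartheta=\lim\int_{\mathcal A}|\nabla(u_N-u)|^2$, and put
\[
\mathcal D=|m'-m|^2+\|\nabla\phi\|^2+\vartheta .
\]
Since $\nabla u=iju$, we have $\liminf\cE(u_N;\Omega_r)\ge\int_{\Omega_r}|j-m|^2+\vartheta$. We add \eqref{core} and let $r\to0$. Lemma \ref{pv}(a) and the conservation of $W$ give
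\begin{equation}\label{excess}
\liminf\mathcal X_N\ge W(\xi)-W(z(t))+\mathcal D .
\end{equation}
Moreover, since $\int\partial_tq_t=0$, along a subsequence
\begin{equation}\label{Slim}
\lim S(u_N)=2\int B_t:j\otimes j+\sum_lk_l\,\partial_t\Theta_t(\xi_l)+2\int\nabla q_t\cdot\nabla\phi+O(\vartheta).
\end{equation}

\emph{Step 5: two vortices near the same $z_i$.} By \eqref{double} and \eqref{excess}, $\liminf\alpha(u_N)\ge1+\mathcal D$. Since $|\nabla\psi_\xi|\le C$ on $\mathcal A$, \eqref{Slim} gives $|\lim S(u_N)|\le C(1+\mathcal D)$. Thus \eqref{goal} holds.

\emph{Step 6: one vortex near each $z_i$.} Write $\xi_i=z_i+y_i$ with $z=z(t)$. Then $L(u_N)\to\Lambda|y|^2-F\cdot y$. By \eqref{excess}, Taylor's formula and \eqref{Lam},
\begin{equation}\label{coer}
\liminf\alpha(u_N)\ge|y|^2+\mathcal D .
\end{equation}
It remains to show that the terms of first order cancel in \eqref{Slim}. On $\mathcal A$ we have $j'=j_t+O(|y|+|m'-m|)$. By the definition of $q_t$,
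\[
4\int B_tj_t\cdot\nabla\phi+2\int\nabla q_t\cdot\nabla\phi=0 .
\]
Up to $O(|y|^2+\mathcal D)$, we may therefore replace $j$ by $j'$ in \eqref{Slim} and drop the term with $q_t$. Next,
\[
d_i\nabla\Theta_t(\xi_i)=2\Lambda y_i-F_i,\qquad d_i\partial_t\Theta_t(\xi_i)=-(2\Lambda y_i-F_i)\cdot\dot z_i-\dot F_i\cdot y_i .
\]
Lemma \ref{pv}(b) now gives
\begin{equation}\label{Sfin}
\lim S(u_N)=\sum_i\big[(2\Lambda y_i-F_i)\cdot(w_i-\dot z_i)-\dot F_i\cdot y_i\big]+O(|y|^2+\mathcal D).
\end{equation}
Let $\mathsf J$ be the antisymmetric matrix $(\mathsf Jy)_i=-d_iy_i^\perp/(2\pi)$, and let $\mathsf H=\nabla^2W(z)$. Then $\dot z_i=2m+(\mathsf JF)_i$ and $w_i=2m'+(\mathsf J\nabla W(\xi))_i$. Hence
\[
w_i-\dot z_i=2(m'-m)+(\mathsf{JH}y)_i+O(|y|^2).
\]
Translation invariance of $W$ gives $\sum_iF_i=0$ and $\dot F=\mathsf{HJ}F$. The first order terms in \eqref{Sfin} therefore add up to
\[
-F\cdot\mathsf{JH}y-(\mathsf{HJ}F)\cdot y=0 .
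\]
We conclude that $|\lim S(u_N)|\le C(|y|^2+\mathcal D)$. With \eqref{coer} this proves \eqref{goal}, and hence (a).

Under the assumptions of (b) only the case of Step 6 can occur, and \eqref{coer} gives $y=0$ and $\mathcal D=0$. Hence $j=j_t$, and $u$ equals $\varphi_t$ up to a constant phase. Every subsequence has a further subsequence with this property, which proves (b). \qed

\subsection{Product states}

We prove Theorem \ref{main}(b). Write $\phi=\phi_N$ and $\Psi=\phi^{\otimes N}$. Since $\|\phi\|_4\ge1$, the energy assumption gives $\|\nabla\phi\|^2\le C\ln N$. In the state $\Psi$ the observable $\cJ(X)$ has mean $\int X\cdot j(\phi)$ and variance at most $CN^{-1}\ln N$. This proves \eqref{H1} for $\Psi$.

By Young's inequality, $\iint v(x-y)|\phi(x)|^2|\phi(y)|^2\le\|\phi\|_4^4$. Together with $\int j(\phi)\to m$, this gives $\bar e:=\langle\hE\rangle_\Psi\le E+o(1)$.

Let $\mathfrak q=1-|\phi\rangle\langle\phi|$. We have $(\hE-\bar e)\Psi=\Xi_1+\Xi_2$, where
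\[
\Xi_1=\frac1N\sum_j\mathfrak q_j\big[(p-m)^2+g(N-1)\,v*|\phi|^2\big]_j\Psi,\qquad\Xi_2=\frac gN\sum_{j<k}\mathfrak q_j\mathfrak q_k\,v(x_j-x_k)\Psi .
\]
The terms of $\Xi_1$ are orthogonal, so $\|\Xi_1\|\le Cb/\sqrt N$.

For a symmetric $\Phi$, let $\Phi_2(x_1,x_2)$ be the partial scalar product of $\mathfrak q_1\mathfrak q_2\Phi$ with $\phi^{\otimes(N-2)}$. The projectors $\mathfrak q_k\prod_{l\ne1,k}(1-\mathfrak q_l)$, $k\ge2$, are mutually orthogonal and do not act on $x_1$. With Lemma \ref{quantum}(b) we get
\[
(N-1)\|(1+p_1^2)^{1/2}\Phi_2\|^2\le\|(1+p_1^2)^{1/2}\mathfrak q_1\Phi\|^2\le C\ln N\,\langle\hE+1\rangle_\Phi .
\]
Moreover $\|(1+p_1^2)^{-1/2}v(x_1-x_2)\phi\otimes\phi\|^2\le C\|v\|_{H^{-1}}^2\le C\ln N$, and
\[
\langle\Phi,\Xi_2\rangle=\tfrac12g(N-1)\langle\Phi_2,v(x_1-x_2)\,\phi\otimes\phi\rangle .
\]
Therefore
\[
|\langle\Phi,(\hE-\bar e)\Psi\rangle|\le C\,\frac{b\ln N}{\sqrt N}\,\langle\hE+1\rangle_\Phi^{1/2}.
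\]
This extends to the form domain by density. We take $\Phi=(\hE-\bar e)^{-1}\one(\hE>E+\delta)\Psi$, for which $\langle\hE+1\rangle_\Phi\le C_\delta\ln N$. By \eqref{par},
\[
\|\one(\hE>E+\delta)\Psi\|^2\le C_\delta\,bN^{-1/2}(\ln N)^{3/2}\to0 .
\]
The operator $\cJ(m)$ commutes with $\hE$ and converges to $|m|^2$ in probability. Hence $\Psi$ satisfies \eqref{H2} with $H$ in place of $H_N$.

With $f_0$ as at the beginning of Section \ref{secproof}, Proposition \ref{replace} gives $\|f_0(H_N)\Psi-\Psi\|\to0$. The range of $f_0(H_N)$ lies in $\mathcal H_N$. So $\Psi$ differs from its normalized projection onto $\mathcal H_N$ by $o(1)$, and this projection satisfies \eqref{H1} and \eqref{H2}. \qed

\end{document}
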